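\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{thmA}{Main Result 1}
\newtheorem*{thmB}{Main Result 2}
\newtheorem*{thmC}{Main Result 3}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}
\newcommand{\bH}{\mathbb H}
\newcommand{\bM}{\mathbb M}
\newcommand{\bV}{\mathbb V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\bN}{\mathbf N}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\kk}{\mathbf k}
\newcommand{\su}{\mathsf u}
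\newcommand{\la}{\lambda}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sprod}{\sideset{}{'}\prod}

\title[Spherical DAHA of type $C^\vee C_n$ and S-duality]
{K-theoretic construction of spherical double affine Hecke algebras of type $C^\vee C_n$ and S-duality of canonical bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Kato's exotic geometry to the loop group of $\mathrm{Sp}_{2n}$. We deduce that the quantized K-theoretic Coulomb branch of $\mathrm{Sp}_{2n}$ with one antisymmetric and four fundamental hypermultiplets is the spherical double affine Hecke algebra of type $C^\vee C_n$, integrally and at every value of the six parameters. This settles a conjecture of Yoshida. We then construct a canonical basis of this algebra, indexed by magnetic and electric charges, and prove S-duality for it in every rank: $\mathrm{SL}_2(\Z)$ permutes the basis through its linear action on charges, and transforms the structure constants by the triality of $\mathrm{Spin}_8$.
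\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%=====================================================
\section{Introduction}
%=====================================================

\subsection{Background}
A double affine Hecke algebra (DAHA) with equal parameters is the equivariant K-group of an affine Steinberg variety \cite{Va05,VV10}. Braverman, Finkelberg and Nakajima \cite{BFN18} replaced the adjoint representation in this picture by an arbitrary representation $\bN$ of a reductive group $G$. The resulting convolution algebra is the quantized K-theoretic Coulomb branch, the mathematical model for the loop operators of a four-dimensional gauge theory. When $G$ is a product of general linear groups, minuscule cocharacters supply explicit elements. In that case the algebra has been related to cyclotomic DAHAs \cite{BEF20}, to shifted quantum affine algebras \cite{FT19} and to K-theoretic Hall algebras \cite{JN26}.

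The group $\mathrm{Sp}_{2n}$ has no nonzero minuscule cocharacter, and less is known. Let $V$ be its standard module and let
\[
\bN=V^{\oplus4}\oplus\wedge^2V .
\]
Yoshida \cite{Yo25} conjectured that the quantized Coulomb branch of $(\mathrm{Sp}_{2n},\bN)$ is the spherical subalgebra of the six-parameter DAHA of type $C^\vee C_n$ \cite{No95,Sa99}. The case $n=1$ is known \cite{AS24,Yo25}. For $n\ge2$ he matched the smallest 't~Hooft loop with the Koornwinder operator. Recent work includes formulas for quasi-minuscule monopole operators \cite{SSWX26} and the deformation theory of this DAHA \cite{Gr26}. To our knowledge the conjecture has remained open for $n\geq2$.

The same gauge theory is the subject of an older prediction, S-duality. According to Seiberg and Witten \cite{SW94} for $n=1$, and to \cite{ASTY97,DLS97} in general, it has a duality group $\mathrm{SL}_2(\Z)$ which acts on the flavor group $\mathrm{Spin}_8$ by triality. Following Kapustin \cite{Kap06}, the Wilson--'t~Hooft loops are labelled by Weyl group orbits of pairs (magnetic charge, electric charge), and duality should permute them by the linear action on these pairs. A projective action of $\mathrm{SL}_2(\Z)$ on the DAHA is known \cite{Sa99,IS20}. The prediction asks in addition for a basis of loop operators that is permuted in this way. For $n=1$ such a basis comes from curves on the four-holed sphere. We know of no earlier construction for $n\geq2$.

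Our starting point is the exotic representation $\bV=V^{\oplus2}\oplus\wedge^2V$, which Kato \cite{Ka09} used to realize the three-parameter affine Hecke algebra of type C. Luo, Xu and Yang \cite{LXY26} attached subspaces of $\bV$ to all parabolic subgroups and identified the resulting convolution algebras with endomorphism algebras of induced modules. They need no generators. Instead they compare leading terms at the longest double coset representatives, where the parabolic and the Borel versions of the exotic Steinberg variety have the same fibers.

We observe that the loop space of $\bN$ is the affine analog of $\bV$: two copies of $V$ serve one end of the affine Dynkin diagram, and the other two serve the other end. The Coulomb branch is then the parabolic version of an exotic affine Steinberg variety, and the argument of \cite{LXY26} proves Yoshida's conjecture. The identification gives one algebra both the symmetries visible in geometry and those visible in the DAHA. We use the two together to prove S-duality.

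\subsection{Main results}

\subsubsection{The Coulomb branch}
Let $\cA_0$ be the group ring of the weight lattice of $\mathrm{Spin}_8\times\mathrm{SL}_2$, and let $\cA=\cA_0[v^{\pm1}]$. Let $\bA$ be the quantized K-theoretic Coulomb branch of $(\mathrm{Sp}_{2n},\bN)$ over $\cA$. We always use the definition of \cite{BFN18}, which is the mathematical form of the loop operator algebra in \cite{Yo25}. Let $\bH$ be the DAHA of type $C^\vee C_n$ over $\cA$, and let $\bM$ be the $\bH$-module induced from the trivial character of the finite Hecke algebra.

\begin{thmA}[Theorem~\ref{thm:sph}]
For every homomorphism from $\cA$ to a field $\kk$, there is an algebra isomorphism $\kk\otimes\bA\simeq\End_{\kk\otimes\bH}(\kk\otimes\bM)^{\mathrm{op}}$. Hence $\kk\otimes\bA\simeq e(\kk\otimes\bH)e$ whenever the symmetrizing idempotent $e$ is defined over $\kk$.
\end{thmA}

Roots of unity and positive characteristic are allowed.

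\subsubsection{Canonical basis}
Let $\Lambda=\Z^n$ and let $W$ be the Weyl group. An element $b\in\bA$ is a difference operator, with normalized coefficients $b_\la$ for $\la\in\Lambda$; see \eqref{eq:coef}. There is a bar anti-involution of $\bA$ which replaces $v$ by $v^{-1}$ in each coefficient. Let $\chi^\la_\mu$ be the irreducible character, with extremal weight $\mu$, of the centralizer of the cocharacter $\la$.

\begin{thmB}[Theorem~\ref{thm:basis}]
For each $(\la,\mu)\in(\Lambda\oplus\Lambda)/W$ there is a unique bar-invariant $L_{\la,\mu}\in\bA$ whose leading coefficient is $\chi^\la_\mu$, at $\la$, and whose lower coefficients vanish at $v=0$. These elements form an $\cA$-basis. Its structure constants lie in $R(\mathrm{Spin}_8\times\mathrm{SL}_2)[v^{\pm1}]$.
\end{thmB}

\subsubsection{S-duality}
Let $\mathrm{SL}_2(\Z)$ act linearly on $\Lambda\oplus\Lambda$. Let it act on $\cA$ through $\mathrm{SL}_2(\Z/2)\simeq S_3$, by the diagram automorphisms of $\mathrm{Spin}_8$.

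\begin{thmC}[Theorem~\ref{thm:S}]
For every $g\in\mathrm{SL}_2(\Z)$, the semilinear map $L_\gamma\mapsto L_{g\gamma}$ is a ring automorphism of $\bA$. It commutes with the normalized Schur trace.
\end{thmC}

The definition of $L_{\la,\mu}$ treats $\la$ and $\mu$ very differently, so the proof is indirect. The basis is almost orthonormal for the Schur trace. We show by a positivity argument that Sahi's duality preserves this trace up to a scalar, and we then characterize the basis as Lusztig does in \cite[\S14.2]{Lu93}.

The trace and its positivity come from the physics literature \cite{GKL12,GT24}. So does the expectation that simple loop operators are bar-invariant and almost orthonormal; cf.\ \cite{AG25}. Our analysis of positive traces is modelled on the rank one theory of \cite{EKRS21,Kl22}. Cautis and Williams \cite{CW23} define a basis of $\bA$ by simple coherent sheaves. We do not prove that it agrees with ours, and we make no claim about positivity of structure constants.

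\subsection{Organization}
Section~\ref{sec:pre} recalls the DAHA and sets up the affine exotic geometry. Section~\ref{sec:daha} proves Main Result 1. Section~\ref{sec:basis} constructs the canonical basis, and Section~\ref{sec:S} proves S-duality. Appendix~\ref{app} lists the facts from equivariant K-theory that we use.

%=====================================================
\section{Preliminaries}\label{sec:pre}
%=====================================================

\subsection{Symplectic group and parameters}
Let $G=\mathrm{Sp}_{2n}(\C)\supset B\supset T$. We identify both the characters and the cocharacters of $T$ with $\Lambda=\bigoplus_i\Z\epsilon_i$, paired by the standard inner product. The roots are $\Pi=\{\pm\epsilon_i\pm\epsilon_j,\pm2\epsilon_i\}$, where $i\ne j$, and the simple roots are $\alpha_i=\epsilon_i-\epsilon_{i+1}$ and $\alpha_n=2\epsilon_n$. The Weyl group $W$ consists of signed permutations; in particular $-1\in W$.

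For $\la\in\Lambda$, let $\la^+$ be its dominant conjugate and $W_\la$ its stabilizer. We call $\la$ regular if $W_\la=1$. Write $\nu\preceq\la$ if $\nu$ lies in the convex hull of $W\la$, and $\nu\prec\la$ if moreover $\nu\notin W\la$. Put $\chi_\mu=\chi^0_\mu$, an irreducible character of $G$.

In coordinates,
\[
\cA_0=\Z[m_1^{\pm1},\dots,m_4^{\pm1},\varsigma^{\pm1},\kappa^{\pm1}]/(\varsigma^2-m_1m_2m_3m_4).
\]
Let $\K$ be the fraction field of $\cA=\cA_0[v^{\pm1}]$, and put
\[
q=v^2,\qquad a_f=-vm_f,\qquad t=v\kappa,\qquad \eta_i=-v\varsigma t^{n-i},\qquad \eta^\la=\prod_i\eta_i^{\la_i}.
\]
We use the following involutions of $\cA$, which fix the generators not shown:
\begin{align*}
\sigma_f&:\ m_f\mapsto m_f^{-1},\quad \varsigma\mapsto\varsigma/m_f\quad(1\le f\le4),\qquad\qquad \sigma_\kappa:\ \kappa\mapsto\kappa^{-1},\\
\sigma&:\ m_1\leftrightarrow\varsigma,\quad m_f\mapsto m_1m_f/\varsigma\quad(2\le f\le4).
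\end{align*}
The maps $\sigma$ and $\sigma_4$ generate the group $S_3$ of diagram automorphisms of type $D_4$.

Let $R=\cA[x_1^{\pm1},\dots,x_n^{\pm1}]$, with fraction field $Q$. The affine Weyl group $W_a=\Lambda\rtimes W$ acts on $R$, with $\tau_\la(x^\mu)=q^{(\la,\mu)}x^\mu$. Its extra simple reflection $s_0$ sends $x_1$ to $qx_1^{-1}$, and we put $x^{\alpha_0}=qx_1^{-2}$. A \emph{root factor} is an element $1-q^jx^\alpha$ with $j\in\Z$ and $\alpha\in\Pi$. Let $\Sigma$ be the set of $W$-invariant products of root factors, and let $R_\Sigma=\Sigma^{-1}R$.

Let $\bD=\bigoplus_\la Q\tau_\la$ be the algebra of difference operators, on which $W$ acts by conjugation. Restricting an operator to $W$-invariant functions gives the $Q$-linear map
\[
\operatorname{res}:Q\rtimes W_a\to\bD,\qquad \tau_\la w\mapsto\tau_\la\quad(w\in W).
\]

\subsection{Double affine Hecke algebra}
For $0<i<n$ put $p_i=1-tx^{\alpha_i}$ and $t_i=t$. Put
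\begin{align*}
p_n&=(1-a_1x_n)(1-a_2x_n),& t_n&=-a_1a_2,\\
p_0&=(1-a_3x_1^{-1})(1-a_4x_1^{-1}),& t_0&=-a_3a_4/q .
\end{align*}
Let $\bH\subset Q\rtimes W_a$ be the ring generated by $R$ and Noumi's operators
\begin{equation}\label{eq:Ti}
T_i=t_i+\frac{p_i}{1-x^{\alpha_i}}(s_i-1)\qquad(0\le i\le n),
\end{equation}
and let $Y_i=\eta_i^{-1}(T_i\cdots T_{n-1})(T_n\cdots T_1T_0)(T_1^{-1}\cdots T_{i-1}^{-1})$. We use the following standard results \cite{No95,Sa99,St00,Mac03}.

\begin{itemize}
\item[(H1)] The algebra $\bH_\K=\K\otimes\bH$ is the DAHA of type $C^\vee C_n$, and it acts faithfully on $\K\otimes R$. Its defining relations are $(T_i-t_i)(T_i+1)=0$, the braid relations, and the formula for $T_if-s_i(f)T_i\in R$ given by \eqref{eq:Ti}.
\item[(H2)] The $Y_i$ commute. For $f\in\Z[\Lambda]^W$, the element $f(Y)$ commutes with all $T_i$, and
$f(Y)\chi_\mu\in f(q^\mu\eta)\chi_\mu+\sum_{\nu\prec\mu}\cA\chi_\nu$ for dominant $\mu$.
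\item[(H3)] There is an anti-involution $*$ of $\bH$ which inverts all $T_i$, $x_i$, $Y_i$ and all of $v,m_f,\varsigma,\kappa$.
\item[(H4)] (Sahi's duality.) There is a $\sigma$-semilinear anti-involution $\varphi$ of $\bH$ which fixes $T_1,\dots,T_n$ and exchanges $x_i$ with $Y_i^{-1}$.
\end{itemize}
In the notation of \cite{Sa99} we have $(a_1,a_2,a_3,a_4)=(a,b,c,d)$ and $\eta_n=(t_0t_n)^{1/2}$, our $T_i$ is $t_i^{1/2}T_i$, and $\sigma$ exchanges $t_0$ and $u_n$.

The relations in (H1) are unchanged when products are reversed. So there is also an $\cA$-linear anti-involution $\iota$ fixing all $T_i$ and $x_i$. For dominant $\la$, the element $Y^\la$ is a multiple of $T_{\tau_\la}$, and $T_{\tau_\la}T_{w_0}=T_{w_0}T_{\tau_{-\la}}$, where $w_0\in W$ is the longest element. Hence $\iota(Y^\la)=T_{w_0}^{-1}Y^\la T_{w_0}$ for all $\la$, and $\iota$ fixes $f(Y)$ for $f\in\Z[\Lambda]^W$.

Let $\bH_0$ be the subalgebra generated by $T_1,\dots,T_n$. Its trivial character is $T_i\mapsto t_i$. Let $\pi\in\cA$ be the value of this character on $\sum_{w\in W}T_w$. Then $e=\pi^{-1}\sum_{w\in W}T_w$ is an idempotent, which projects $\K\otimes R$ onto $\K\otimes R^W$.

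\subsection{The affine exotic representation}
Let $\cO=\C[[\varpi]]$ and $\mathcal K=\C(\!(\varpi)\!)$. Let $I\subset G_\cO$ be the Iwahori subgroup over $B$, and let $I_0,\dots,I_n$ be the minimal parahoric subgroups. Write $\bN=V_1\oplus\dots\oplus V_4\oplus\wedge^2V$, and attach the parameters $a_1,\dots,a_4,t$ to the five summands.

Let $\breve G=G\times(\C^\times)^6$ and $\breve T=T\times(\C^\times)^6$. Five of the new factors scale the summands of $\bN$, and the last rotates $\varpi$. We embed the representation ring of $\breve T$ in $R$ as follows: $\varpi^j\mathfrak g_\alpha$ has weight $q^jx^\alpha$, and $\varpi^jM_\beta$ has weight $a^{-1}q^{j+1}x^\beta$ if $M$ is the summand with parameter $a$. The scalars of all K-groups are extended to $\cA$. The Euler class of a module or vector bundle $E$ is $\eu(E)=\sum_i(-1)^i[\wedge^iE^*]$.

Let $\bV^+$ be the sum of the positive weight spaces of Kato's module $V_1\oplus V_2\oplus\wedge^2V$. The \emph{exotic lattice} is
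\[
\bN^+=\varpi^{-1}\bV^+\oplus\bN_\cO .
\]

\begin{lem}\label{lem:lattice}
\begin{enumerate}
\item The lattice $\bN^+$ is $I$-stable, $\bN_i^+=\bN^+\cap s_i\bN^+$ is $I_i$-stable, and $\eu(s_i\bN^+/\bN_i^+)=p_i$.
\item If $w=s_{i_1}\cdots s_{i_l}$ is reduced, then $\eu(w\bN^+/(\bN^+\cap w\bN^+))=\prod_js_{i_1}\cdots s_{i_{j-1}}(p_{i_j})$.
\item If $w$ is shortest in $wW$, then $w(\varpi^{-1}\bV^+)\subset\bN^+$.
\item If $\la$ is dominant, then $\bN^+\cap\varpi^\la\bN_\cO=\bN_\cO\cap\varpi^\la\bN_\cO$.
\end{enumerate}
\end{lem}

\begin{proof}
Attach to $\varpi^jM_\beta$ the affine function $\xi\mapsto(\beta,\xi)+j+r$ on $\mathbb R^n$, where $r=\frac12$ for $M=V_3,V_4$ and $r=1$ otherwise. This assignment is $W_a$-equivariant. For $\beta\neq0$ it produces each short affine root once, and half of each long affine root twice.

A root subgroup changes these functions by nonnegative multiples of its affine root. So the weight spaces whose functions are positive at $\xi$ span a lattice stable under the parahoric subgroup of $\xi$. This lattice is $\bN^+$ on the alcove $\frac12>\xi_1>\dots>\xi_n>0$, and it is $\bN_i^+$ at a general point of the $i$-th wall.

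The quotient $s_i\bN^+/\bN_i^+$ consists of the lines whose functions are negative multiples of $\alpha_i$. These are $\varpi^{-1}(\wedge^2V)_{-\alpha_i}$ for $0<i<n$, $\varpi^{-1}(V_1\oplus V_2)_{-\epsilon_n}$ for $i=n$, and $\varpi^{-1}(V_3\oplus V_4)_{\epsilon_1}$ for $i=0$. This proves (1).

Part (2) holds because a reduced gallery crosses each separating wall once and crosses no other wall. In (3), the functions of $\varpi^{-1}\bV^+$ are positive multiples of positive finite roots, and $w$ keeps these roots positive. In (4), a positive weight occurs in $\varpi^\la\bN_\cO$ only with nonnegative powers of $\varpi$.
\end{proof}

Part (4) is the affine form of the coincidence of fibers used in \cite{LXY26}.

\subsection{Exotic affine Steinberg varieties}
Let $\Gr=G_{\mathcal K}/G_\cO$. Define
\begin{align*}
\bZ&=\{(gI,s)\mid s\in\bN^+\cap g\bN^+\},\\
\bZ'&=\{(gG_\cO,s)\mid s\in\bN^+\cap g\bN_\cO\},\\
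\cR&=\{(gG_\cO,s)\mid s\in\bN_\cO\cap g\bN_\cO\}.
\end{align*}
Here $\cR$ is the space of triples of \cite{BFN18}, and by definition $\bA=K^{\breve G}(\cR)$. Variants of $\cR$ for Iwahori-stable lattices were introduced in \cite{BEF20,We16}.

Each of the three spaces is closed in a vector bundle $F$ over $G_{\mathcal K}/I$ or $\Gr$, whose fiber is $g\bN^+$ or $g\bN_\cO$. Push a class forward to $F$, apply the Thom isomorphism, and expand the result in the classes of the fixed points $wI$ or $\varpi^\la G_\cO$. This defines $R$-linear maps
\[
\loc:K^{\breve T}(\bZ)\to Q\rtimes W_a,\qquad \loc:K^{\breve T}(\bZ')\to\bD,\qquad \loc:K^{\breve T}(\cR)\to\bD .
\]
The induced map $\bA\to\bD^W$ is a ring homomorphism; see Appendix~\ref{app}. The \emph{support} of an operator is the set of $w$, or of $\la$, with nonzero coefficient.

%=====================================================
\section{Construction of spherical double affine Hecke algebras}\label{sec:daha}
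%=====================================================

In this section we compute the images of the K-groups of $\bZ$, $\bZ'$ and $\cR$, in that order.

\subsection{Leading terms}
Let $\mathbf Y$ be one of $\bZ,\bZ',\cR$. For a fixed point $w$ of its base, let $C_w$ be the $I$-orbit of $w$, and put $\ell_w=\eu(F_w/\mathbf Y_w)/\eu(T_wC_w)$.

\begin{lem}\label{lem:cells}
The map $\loc$ is injective on $K^{\breve T}(\mathbf Y)$. For each $w$, its image contains an element supported on the Bruhat interval below $w$, with coefficient $\ell_w$ at $w$. Any such family is an $R$-basis of the image.
\end{lem}

\begin{proof}
Over $C_w$ the space $\mathbf Y$ is a vector bundle, so the K-group of this piece is $R$, generated by the structure sheaf. Extend that sheaf over $\overline{C_w}$. By (K1) the extensions span $K^{\breve T}(\mathbf Y)$. By (K3) their images have the stated form, so they are linearly independent. Any other such family differs from this one by a unitriangular matrix over $R$.
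\end{proof}

Let $\mathsf N$ be the set of pairs $(\pm\epsilon_i,a_f)$ and $(\pm\epsilon_i\pm\epsilon_j,t)$; it lists the nonzero weights of $\bN$ with their parameters. For a function $\Phi$ of such pairs, write
\[
\sprod\Phi(\beta,a)=\prod_{(\beta,a)\in\mathsf N}\Phi(\beta,a)\Big/\prod_{\alpha\in\Pi}\Phi(\alpha,1).
\]
In these products we abbreviate $k=(\beta,\la)$ and $k_+=\max(k,0)$. With $(u;q)_k=\prod_{j=0}^{k-1}(1-uq^j)$, define
\[
c_\la=\eta^{-\la^+}\sprod(ax^\beta;q)_{k_+},\qquad \su_\la=c_\la\tau_\la .
\]
We write each $b\in\bD^W$ in the form
\begin{equation}\label{eq:coef}
b=\sum_\la b_\la(v^\la x)\,\su_\la ,
\end{equation}
and we call the rational functions $b_\la(y)$ its \emph{coefficients}. They satisfy $b_{w\la}=w(b_\la)$. In particular $b_{-\la}(y)=b_\la(y^{-1})$. If $\la$ is $\preceq$-maximal in the support of $b$, then $b_\la$ is a \emph{leading} coefficient. For $f\in Q^{W_\la}$, let $M_\la[f]\in\bD^W$ be the operator supported on $W\la$ with coefficient $f$ at $\la$.

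\begin{lem}\label{lem:lead}
The map $\loc$ embeds $\bA$ in $\bD^W$, and the following hold.
\begin{enumerate}
\item Leading coefficients of elements of $\bA$ lie in $R$. Each $f\in R^{W_\la}$ equals $b_\la$ for some $b\in\bA$ supported on $\{\nu\preceq\la\}$.
\item If $b\in\bA$, then $b_\la(v^\la x)\in R_\Sigma$ for all $\la$.
\item For each $\la$ there is $z\in\Sigma$ such that $zM_\la[f]\in\bA$ for all $f\in R^{W_\la}$.
\end{enumerate}
\end{lem}

\begin{proof}
The orbit $\Gr_\la=G_\cO\varpi^\la$ is an affine bundle over a partial flag variety, and $\cR$ is a vector bundle over it. So the $\breve G$-equivariant K-group of this stratum is $R^{W_\la}$. The closure order on orbits is $\preceq$. The numerator of $c_\la$ is
\[
E_\la:=\prod_{\mathsf N}(ax^\beta;q)_{k_+}=\eu(F_\la/\cR_\la).
\]
Its denominator is $\eu(T_\la\Gr_\la)$, up to a $W_\la$-invariant unit. Injectivity and (1) now follow as in Lemma~\ref{lem:cells}.

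The fiber $\cR_\la$ has image $E_\la\tau_\la=\eu(T_\la C_\la)\ell_\la\tau_\la$. By Lemma~\ref{lem:cells}, these fibers form a basis of $K^{\breve T}(\cR)$ once $\Sigma$ is inverted. This gives (2).

By (1), (2) and induction on $\la$, each $M_\la[f]$ lies in $\Sigma^{-1}\bA$. Since $R^{W_\la}$ is finite over $R^W$, we obtain (3).
\end{proof}

In the same way, the leading coefficients of elements of $\loc K^{\breve G}(\Gr)$ lie in $E_\la^{-1}R$. This space contains $\bA$.

\subsection{Realization of $\bH$ and of the induced module}
Put $\bM=\operatorname{res}(\bH)\subset\bD$.

\begin{thm}\label{thm:daha}
The map $\loc$ identifies $K^{\breve T}(\bZ)$ with $\bH$, and $K^{\breve T}(\bZ')$ with $\bM$. The right $\bH_0$-module $\bH$ is free, and $\bM\simeq\bH\otimes_{\bH_0}\cA$ for the trivial character.
\end{thm}

\begin{proof}
Put
\[
\widetilde T_i=\frac{s_i(p_i)}{1-x^{\alpha_i}}+\frac{p_i}{1-x^{-\alpha_i}}s_i .
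\]
The operator $\widetilde T_i+x^{\alpha_i}T_i$ has no $s_i$-term and preserves $R$, so it lies in $R$. Hence $\bH$ is spanned over $R$ by the words $\widetilde T_{\mathbf i}=\widetilde T_{i_1}\cdots\widetilde T_{i_l}$.

Fix a word $\mathbf i$, not necessarily reduced. On the Bott--Samelson variety $I_{i_1}\times^I\dots\times^II_{i_l}/I$ consider the bundles
\[
\mathbf L_j=g_1\cdots g_j\bN^+,\qquad \mathbf L_j'=g_1\cdots g_j\bN^+_{i_j}.
\]
By Lemma~\ref{lem:lattice}(1), $\mathbf L_j'$ is a subbundle of both $\mathbf L_{j-1}$ and $\mathbf L_j$. Start with the structure sheaf of $\mathbf L_0$. Restrict it to $\mathbf L_1'$, push it to $\mathbf L_1$, restrict to $\mathbf L_2'$, and continue. By (K2) we obtain a class on $\mathbf L_l$ with support in $\{s\in\bN^+\}$, whose Thom image is $\prod_j\eu(\mathbf L_j/\mathbf L'_j)$.

Push this class forward to $\bZ$. By (K3) its image under $\loc$ is $\widetilde T_{\mathbf i}$. If we first restrict it to $g_1\cdots g_l\bN_\cO$ and then push it to $\bZ'$, its image is $\operatorname{res}(\widetilde T_{\mathbf i})$. So the two images of $\loc$ contain $\bH$ and $\bM$.

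Now let $\mathbf i$ be a reduced word for $w$. By Lemma~\ref{lem:lattice}(2), the coefficient of $w$ in $\widetilde T_{\mathbf i}$ is the element $\ell_w$ for $\bZ$. If $w$ is shortest in $wW$, this is also the coefficient of $wW$ in $\operatorname{res}(\widetilde T_{\mathbf i})$. By Lemma~\ref{lem:lattice}(3), it then equals $\ell_{wW}$ for $\bZ'$. Lemma~\ref{lem:cells} gives the reverse inclusions.

It follows that the $T_w$ form an $R$-basis of $\bH$, and that the $\operatorname{res}(T_w)$ with $w$ shortest in $wW$ form an $R$-basis of $\bM$. This proves the last assertion.
\end{proof}

\subsection{Realization of the spherical subalgebra}
We identify $\bM$ with $\bH e$ by $\operatorname{res}(h)\mapsto he$.

\begin{thm}\label{thm:sph}
\begin{enumerate}
\item We have $\bA=\bM\cap\bD^W=\pi^{-1}(\bH\cap e\bH_\K e)$.
\item For every homomorphism from $\cA$ to a field $\kk$, right multiplication gives an isomorphism $\kk\otimes\bA\simeq\End_{\kk\otimes\bH}(\kk\otimes\bM)^{\mathrm{op}}$. If $\pi\ne0$ in $\kk$, then $\kk\otimes\bA\simeq e(\kk\otimes\bH)e$.
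\end{enumerate}
\end{thm}

\begin{proof}
The space $\cR$ is closed in $\bZ'$, and both lie in the same bundle $F$. Hence $\bA\subset\bM\cap\bD^W$.

Conversely, let $b\in\bM\cap\bD^W$, and let $\la$ be dominant and $\preceq$-maximal in its support. The cell $C_\la$ is open in $\Gr_\la$, so $\la$ is also maximal in the support for the Bruhat order. By Lemma~\ref{lem:cells}, the coefficient of $\tau_\la$ in $b$ lies in $R\ell_\la$, where $\ell_\la$ is computed for $\bZ'$. By Lemma~\ref{lem:lattice}(4), the fibers of $\bZ'$ and $\cR$ at $\varpi^\la$ coincide. Therefore $R\ell_\la=Rc_\la$, and $b_\la\in R^{W_\la}$. By Lemma~\ref{lem:lead}(1) we can cancel this leading term with an element of $\bA$. Only finitely many elements lie below the support, so induction gives $b\in\bA$.

The $W$-invariant part of $\bH e$ is $\bH e\cap e\bH_\K e$. Since $\bH$ is free over $\bH_0$ and $\bH_0\cap\K e=\cA\pi e$, we have $\bH\cap\bH_\K e=\bH\pi e$. This finishes (1).

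Root factors and the elements $p_i$, $\ell_\la$, $c_\la$ stay nonzero over $\kk$. So $\kk\otimes\bM$ and $\kk\otimes\bA$ embed in the crossed product $\kk(x)\rtimes\Lambda$. The endomorphisms of the induced module correspond to the $b\in\kk\otimes\bM$ with $T_ib=t_ib$ for $1\le i\le n$. By \eqref{eq:Ti}, these are the $W$-invariant elements. Since $(\kk\otimes R)^{W_\la}=\kk\otimes R^{W_\la}$, the induction above shows that they form $\kk\otimes\bA$. Finally, if $\pi\neq0$ in $\kk$, then $\kk\otimes\bM=(\kk\otimes\bH)e$.
\end{proof}

\begin{cor}\label{cor:inv}
The algebra $\bA$ contains $f(x)$ and $f(Y)$ for all $f\in\Z[\Lambda]^W$. The anti-involutions $*$, $\iota$ and $\varphi$ preserve $\bA$. The first two fix $f(x)$ and $f(Y)$, and $\varphi$ exchanges them.
\end{cor}

\begin{proof}
All three fix $e$ and multiply $\pi$ by a unit. Also $f(x^{-1})=f(x)$.
\end{proof}

%=====================================================
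\section{Construction of canonical bases}\label{sec:basis}
%=====================================================

The bar involution will be the product of two maps. One comes from geometry, and the other is the anti-involution $*$ of the DAHA.

\subsection{Regularity of coefficients}
The ring $\mathbb B=R^W\otimes_\cA R^W$ acts on $\bA$ by $(f\otimes g)\cdot b=fbg$. We have $(h\cdot b)_\la=h_\la b_\la$, where $(f\otimes g)_\la=f(v^{-\la}y)g(v^\la y)$. For $f\in\Z[\Lambda]^W$ and $\nu\in\Lambda$, put
\[
h^{f,\nu}=\prod_{\nu'\in W\nu}\big(1\otimes f-\tau_{\nu'}(f)\otimes1\big)\in\mathbb B .
\]
Then
\begin{equation}\label{eq:h}
h^{f,\nu}_\la(v^\la x)=\prod_{\nu'\in W\nu}\big(f(q^\la x)-f(q^{\nu'}x)\big).
\end{equation}
So $h^{f,\nu}$ kills the coefficients on $W\nu$. If $q^{\nu'}x\notin Wq^\la x$ for all $\nu'\in W\nu$, we can choose $f$ so that \eqref{eq:h} is nonzero at the point $x$.

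\begin{lem}\label{lem:reg}
For $b\in\bA$, the function $b_\la$ is regular at every complex point with $0<|v|<1$ and $|y|=|v|^{s\la}$, where $-1\le s\le1$. It has a Laurent expansion in $\cA_0[\Lambda]^{W_\la}(\!(v)\!)$, which converges for $0<|v|<1$ and $|y|=1$.
\end{lem}

\begin{proof}
Put $x=v^{-\la}y$. If $q^{\nu}x=w(q^\la x)$, then taking absolute values gives
\[
\nu=\tfrac{1-s}2\la+\tfrac{1+s}2w\la\preceq\la .
\]
Hence some product $h$ of elements $h^{f,\nu}$ kills all $b_\nu$ with $\nu\not\preceq\la$, while $h_\la$ is nonzero at the given point. By Lemma~\ref{lem:lead}(1), $h_\la b_\la\in R$. This proves regularity.

By Lemma~\ref{lem:lead}(2), the denominator of $b_\la$ divides a product of factors $1-v^jy^\alpha$. Regularity on $|y|=1$ shows that the factors with $j=0$ are not needed. The others are invertible in $\cA_0[\Lambda](\!(v)\!)$.
\end{proof}

\subsection{Flavor symmetries}
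An automorphism of $\cA$ acts on the functions $b_\la(y)$ by acting on scalars and fixing $y$. The use of Euler classes in the next proof follows Teleman \cite{Te21}.

\begin{prop}\label{prop:flavor}
The formulas
\[
\theta_f(b)_\la=y^\la\,\sigma_f(b_\la)\quad(1\le f\le4),\qquad \theta_\kappa(b)_\la=y^{(2n-2)\la}\,\sigma_\kappa(b_\la)
\]
define ring automorphisms of $\bA$.
\end{prop}

\begin{proof}
Let $M$ be the corresponding summand of $\bN$, with parameter $a$. Write $\theta$ and $\sigma_M$ for the corresponding maps, so that $\sigma_M(a)=q/a$. On a bounded part of $\Gr$, and for $d\gg0$, consider
\[
\eu(gM_\cO/\varpi^dM_\cO)\big/\eu(M_\cO/\varpi^dM_\cO).
\]
Its value at $\varpi^\la$ is
\[
g_\la=\prod_{\beta:\,k>0}\frac{(ax^\beta;q)_k}{(aq^{-k}x^{-\beta};q)_k},
\]
where $\beta$ runs over the weights of $M$. These functions satisfy $g_{\la+\nu}=g_\la\tau_\la(g_\nu)$. Reversing each factor gives
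\begin{equation}\label{eq:flip}
(aq^{-k}x^{-\beta};q)_k=(a/v)^k(-v^kx^\beta)^{-k}(qx^\beta/a;q)_k .
\end{equation}
With $y=v^\la x$, it follows that $g_\la\sigma_M(c_\la)=y^{r\la}c_\la$. Here $r\la=\sum_{k>0}k\beta$, so $r=1$ for $V_f$ and $r=2n-2$ for $\wedge^2V$. Thus $\theta$ is the restriction of the automorphism $u\tau_\la\mapsto\sigma_M(u)g_\la\tau_\la$ of $\bD$.

Call $1-a'q^jx^\beta$ a matter factor if $\beta$ is a weight, possibly zero, of the summand with parameter $a'$. Consider the operators $b\in\bD^W$ with the following two properties:
\begin{itemize}
\item[(i)] all $b_\la(v^\la x)$ lie in $R_\Sigma$;
\item[(ii)] $zb\in\loc K^{\breve G}(\Gr)$ for some $W$-invariant product $z$ of matter factors.
\end{itemize}
Elements of $\bA$ have both properties. Conversely, matter factors are coprime to root factors, so a leading coefficient of such an operator lies in $R$. By Lemma~\ref{lem:lead}(1) and induction, the operator lies in $\bA$.

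The map $\theta$ clearly preserves (i). It preserves (ii) by (K3): the numerator above is the Euler class of a vector bundle on $\Gr$, the denominator is an invariant product of matter factors, and $\sigma_M$ permutes the matter factors up to units. Hence $\theta(\bA)\subset\bA$. Equality follows by looking at leading coefficients.
\end{proof}

The map $\theta_4^2$ multiplies $b_\la$ by $y^{2\la}$. Permuting $V_1,\dots,V_4$ preserves $\cR$ and fixes $c_\la$. Combining these maps gives the following.

\begin{cor}\label{cor:weyl}
The Weyl group of $\mathrm{Spin}_8\times\mathrm{SL}_2$ acts on $\bA$ by ring automorphisms, through its action on the coefficients.
\end{cor}

We denote by $\rho$ the element $-1$ of this group. It inverts $m_f,\varsigma,\kappa$ and fixes $v$.

\subsection{The bar involution}

\begin{lem}\label{lem:Y}
The element $\chi_\la(Y)$ is fixed by $\rho$. It is supported on $\{\nu\preceq\la\}$, and its coefficient at $\la$ is $1$.
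\end{lem}

\begin{proof}
Let $\widehat R=\cA[[x_2/x_1,\dots,x_n/x_{n-1},1/x_n]]$. If $\beta$ is restricted to a single ray, then
\begin{equation}\label{eq:conf}
\sprod(-v^kx^\beta)^k=1,
\end{equation}
because a short root cancels one weight of $\wedge^2V$, and a long root cancels four weights of $V^{\oplus 4}$. We also have
\begin{equation}\label{eq:eta}
\sprod(a/v)^{k_+}=\eta^{2\la^+},\qquad \sprod_{\beta>0}(a/v)^{k_+}=\eta^{\la+\la^+}.
\end{equation}
For $\beta>0$ and $k>0$, the highest term of $(ax^\beta;q)_k$ is $(a/v)^k(-v^kx^\beta)^k$. So $c_\la$ is a unit of $\widehat R$, with constant term $\eta^\la$.

Write $\chi_\la=\sum n_\nu x^\nu$ and $\chi_\la(Y)=\sum d_\nu\tau_\nu$. The functions in \eqref{eq:Ti} and all their $W_a$-translates lie in $\widehat R$, so $d_\nu\in\widehat R$. Let $d_\nu^0$ be its constant term. Comparing coefficients of $x^\mu$ in (H2) gives
\[
\sum_\nu d_\nu^0q^{(\nu,\mu)}=\sum_\nu n_\nu\eta^\nu q^{(\nu,\mu)}
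\]
for all dominant $\mu$. Hence $d^0_\nu=n_\nu\eta^\nu$. So the coefficient $\chi_\la(Y)_\nu$ lies in $\widehat R$ and has constant term $n_\nu\in\Z$.

Suppose that all coefficients of some $b\in\bA$ lie in $\widehat R$. A leading coefficient $b_\nu$ is then a Laurent polynomial with both $b_\nu(y)$ and $b_\nu(y^{-1})$ in $\widehat R$. So it equals its constant term. Applied to $\chi_\la(Y)$, this gives the second assertion. Applied to $\rho(\chi_\la(Y))-\chi_\la(Y)$, whose constant terms all vanish, it gives the first.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $\psi$ be a semilinear automorphism or anti-automorphism of $\bA$ which fixes all $\chi_\la(x)$ and $\chi_\la(Y)$. Suppose that $\psi(v)=v^{\varepsilon}$ in the first case and $\psi(v)=v^{-\varepsilon}$ in the second, where $\varepsilon=\pm1$. Then
\[
\psi(b)_\nu=\psi(b_{\varepsilon\nu})\qquad(b\in\bA,\ \nu\in\Lambda).
\]
\end{lem}

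\begin{proof}
Let $\psi$ act on $\mathbb B$ factorwise, exchanging the factors if it is an anti-automorphism. Then $\psi(h\cdot b)=\psi(h)\cdot\psi(b)$ and $\psi(h)_\nu=\psi(h_{\varepsilon\nu})$. Suppose that $h_\nu=0$ for all $\nu\prec\la$. By Lemma~\ref{lem:Y}, the formula then holds for $h\cdot\chi_\la(Y)=M_\la[h_\la]$.

By \eqref{eq:h}, there are such $h$ with $h_\la\ne0$. An element of $W$ fixes $\tau_\la(R^W)$ pointwise only if it fixes $\la$. By Galois theory, $\tau_\la(R^W)$ therefore spans $Q^{W_\la}$ over $Q^W$. Hence the elements $M_\la[h_\la]$ span $\bD^W$ over $Q^W$. For any $b\in\bA$ the formula thus holds for $(z\otimes1)\cdot b$ with some nonzero $z\in R^W$, and we can cancel $z$.
\end{proof}

Define $\overline b=\rho(b^*)$.

\begin{cor}\label{cor:bar}
The coefficient $\overline b_\la$ is obtained from $b_\la$ by replacing $v$ with $v^{-1}$, and $\iota(b)_\la=b_{-\la}$. The map $\varphi$ commutes with $\rho$ and with the bar involution.
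\end{cor}

\begin{proof}
By Corollary~\ref{cor:inv} and Lemma~\ref{lem:Y}, we may apply Lemma~\ref{lem:rigid} to $*$, to $\iota$, and to the $\cA$-linear automorphisms $(\rho\circ\varphi)^2$ and $(*\circ\varphi)^2$.
\end{proof}

\subsection{The canonical basis}

\begin{thm}\label{thm:basis}
For $\gamma=(\la,\mu)\in(\Lambda\oplus\Lambda)/W$ there is a unique $L=L_\gamma\in\bA$, supported on $\{\nu\preceq\la\}$, such that
\[
\overline L=L,\qquad (L)_\la=\chi^\la_\mu,\qquad (L)_\nu\in v\cA_0[\Lambda][[v]]\quad\text{for }\nu\prec\la .
\]
These elements form an $\cA$-basis, and each is fixed by the Weyl group of $\mathrm{Spin}_8\times\mathrm{SL}_2$. Moreover,
\begin{equation}\label{eq:Tiota}
\theta_4(L_{\la,\mu})=L_{\la,\mu+\la},\qquad \iota(L_{\la,\mu})=L_{\la,-\mu}.
\end{equation}
\end{thm}

\begin{proof}
A leading coefficient of the difference of two solutions is a bar-invariant element of $v\cA_0[\Lambda][v]$. It is therefore zero, which proves uniqueness.

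For existence, assume that the $L_{\nu,\mu'}$ with $\nu\prec\la$ have been constructed. By Lemma~\ref{lem:lead}(1), they form a basis of the part of $\bA$ supported on $\{\nu\prec\la\}$. Choose $b$ supported on $\{\nu\preceq\la\}$ with $b_\la=\chi^\la_\mu$. Then $b-\overline b=\sum r_{\gamma'}L_{\gamma'}$ with $\overline r_{\gamma'}=-r_{\gamma'}$. Subtracting $\sum r^+_{\gamma'}L_{\gamma'}$, where $r^+$ is the part of $r$ of positive degree in $v$, makes $b$ bar-invariant.

Next, run through the dominant $\nu\prec\la$ in a decreasing order. By Lemma~\ref{lem:reg}, the part of $b_\nu$ of nonpositive degree in $v$ is a finite combination of the $\chi^\nu_{\mu'}$. Remove it by subtracting a combination of the $L_{\nu,\mu'}$ with bar-invariant scalars. This does not change the coefficients already treated. The result is $L_\gamma$.

The remaining assertions follow from uniqueness and from the formulas for these maps on coefficients.
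\end{proof}

The structure constants are thus invariant under the Weyl group of $\mathrm{Spin}_8\times\mathrm{SL}_2$. This proves Main Result 2.

%=====================================================
\section{S-duality}\label{sec:S}
%=====================================================

It remains to show that $\varphi$ permutes the canonical basis, and to find the permutation.

\subsection{The Schur trace}
Define
\[
\Delta_\la(y)=\sprod\frac1{(av^{|k|}y^\beta;q)_\infty\,(a^{-1}v^{|k|+2}y^\beta;q)_\infty}\in\cA_0[\Lambda][[v]].
\]
Then $\Delta_{-\la}=\Delta_\la$, and $\Delta_\la\equiv\prod_{(\alpha,\la)=0}(1-y^\alpha)$ modulo $v$. By \eqref{eq:flip}--\eqref{eq:eta},
\begin{equation}\label{eq:uu}
\su_\la\su_{-\la}=\sprod(ax^\beta;q)_{k_+}(qx^\beta/a;q)_{k_+}=\Delta_\la(v^\la x)/\Delta_0(x).
\end{equation}
Let $\oint$ denote the average over the compact torus $T_c=\{|y|=1\}$. The \emph{Schur trace} is
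\[
\Tr(b)=\frac1{|W|}\oint b_0\Delta_0\in\cA_0(\!(v)\!).
\]

A point $p:\cA\to\C$ is \emph{unitary} if $0<v<1$ and $|m_f|=|\varsigma|=|\kappa|=1$ at $p$. At such a point the series converges, and gives a functional $\Tr_p$ on $A_p=\C\otimes_p\bA$. An identity between such series can be checked at the unitary points.

The algebra $A_p$ embeds in $\C(x)\rtimes\Lambda$, so it is a domain. The map $\rho$ induces an antilinear automorphism of $A_p$, and $\rho(b)_{-\la}$ is the complex conjugate of $b_\la$ on $T_c$. A \emph{positive trace} on $A_p$ is a linear functional $\Tr'$ such that $\Tr'(bb')=\Tr'(b'b)$, and $\Tr'(b\rho(b))>0$ for $b\ne0$.

\begin{prop}\label{prop:trace}
For $b,b'\in\bA$ we have
\begin{equation}\label{eq:pair}
\Tr(bb')=\frac1{|W|}\sum_\la\oint b_\la\,b'_{-\la}\,\Delta_\la .
\end{equation}
Hence $\Tr_p$ is a positive trace, and $\Tr(L_\gamma L_{\gamma'})\in\delta_{\gamma\gamma'}+v\cA_0[[v]]$.
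\end{prop}

\begin{proof}
Work at a unitary point. By \eqref{eq:uu}, $(bb')_0\Delta_0=\sum_\la(b_\la b'_{-\la}\Delta_\la)(v^\la x)$. In the $\la$-th term, move the contour from $|y|=v^\la$ to $|y|=1$ through the tori $|y|=v^{s\la}$. The coefficients are regular there by Lemma~\ref{lem:reg}. So is $\Delta_\la$, because each argument in its denominator has modulus $v^{1+|k|+sk}<1$. This proves \eqref{eq:pair}, which is symmetric in $b$ and $b'$.

On $T_c$ the factors of $\Delta_\la$ occur in complex conjugate pairs, which gives positivity. Modulo $v$, the last assertion is Weyl's orthogonality relation for the centralizer of $\la$.
\end{proof}

\subsection{Positive traces}

\begin{prop}\label{prop:unique}
Let $p$ be unitary, and let $\Tr'$ be a positive trace on $A_p$. There is a constant $C>0$ such that $D=\Tr'-C\Tr_p$ vanishes on a nonzero two-sided ideal, and $D(b\rho(b))\ge0$ for all $b$.
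\end{prop}

\begin{proof}
In this proof $R$ means $\C[\Lambda]$, and $A_{\preceq\la}$ is the part of $A_p$ supported on $\{\nu\preceq\la\}$. Let $\cP$ be the multiplicative set generated by the units of $R$ and the irreducible elements
\[
1-\zeta v^jx^\beta,\qquad |\zeta|=1,\quad j\in\Z,\quad \beta\in\{\pm\epsilon_i,\ \pm\epsilon_i\pm\epsilon_{i'}\}\quad(i\neq i').
\]
It contains the root factors and the numerators of \eqref{eq:uu}. It is stable under $x\mapsto v^\la x$ and under complex conjugation on $T_c$.

\smallskip
\emph{Step 1. For each $\la$ there is $z\in\Sigma$ such that $zb_0\in R^W$ and $\Tr'(zb)=\Tr'(zb_0)$ for all $b\in A_{\preceq\la}$.}

Suppose that $h\in R^W\otimes R^W$ satisfies $h_\nu=0$ for $0\ne\nu\preceq\la$. Then $h\cdot b=h_0b_0$, and the trace property gives $\Tr'(h\cdot b)=\Tr'(h_0b)$. The functions $h_0$ so obtained form an ideal of $R^W$.

By \eqref{eq:h}, a common zero $x$ of this ideal satisfies $q^\nu x=wx$ for some $w\in W$ and some $0\ne\nu\preceq\la$. Here $w\ne1$. As $w$ is a signed permutation, one of finitely many root factors vanishes at $x$. By the Nullstellensatz, the ideal meets $\Sigma$.

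\smallskip
\emph{Step 2. The trace has a meromorphic density.}

Put $\ell(F)=\Tr'(\sum_{w\in W}wF)$ for $F\in R$, and let $\la$ be regular. Apply Lemma~\ref{lem:lead}(3), and apply Step 1 to $2\la$. This gives $P\in\cP$ such that, for $f\in PR$ and $b\in A_{\preceq\la}$, we have $M_\la[f]\in A_p$ and
\begin{equation}\label{eq:ell}
\Tr'(M_\la[f]\,b)=\ell\big((fb_{-\la})(v^\la x)\,\su_\la\su_{-\la}\big).
\end{equation}
We take $P$ large enough that the argument of $\ell$ lies in $R$.

Now take $b=\rho(M_\la[f])$. Positivity shows that, for some $P_\la\in\cP$, the functional $F\mapsto\ell(P_\la F(v^\la x))$ is nonnegative on the Laurent polynomials of the form $|F'|^2$ on $T_c$. By the Cauchy--Schwarz inequality, such a functional is bounded on monomials. Hence
\[
|\ell(P_\la x^\mu)|\le\mathrm{const}\cdot v^{-(\la,\mu)}\qquad(\mu\in\Lambda).
\]
A bound of the same form holds for any multiple of $P_\la$. Take $P'=\prod_wP_{w\la}$. Then $\sum_\mu\ell(P'x^\mu)x^{-\mu}$ converges on the domain where $\log_v|x|$ lies in the interior of the convex hull of $W\la$. Write its sum as $P'\omega$.

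The function $\omega$ does not change when $P'$ is replaced by a multiple. As $\la$ varies, the domains exhaust $T$. So $\omega$ is meromorphic on $T$, and $\ell(F)=\oint F\omega$ for $F\in P'R$. Put $\phi=\omega/\Delta_0$. Each component of the polar divisor of $\phi$ is the zero set of a generator of $\cP$.

Enlarge $P$ so that it cancels the poles between the contours $|x|=1$ and $|x|=v^{-\la}$. Then \eqref{eq:uu} and \eqref{eq:ell} give
\begin{equation}\label{eq:phi}
\Tr'(M_\la[f]\,b)=\oint f\,b_{-\la}\,\Delta_\la(y)\,\phi(v^{-\la}y)\qquad(f\in PR,\ b\in A_{\preceq\la}).
\end{equation}

\smallskip
\emph{Step 3. The function $\phi$ is constant.}

Apply \eqref{eq:phi} to both sides of $\Tr'(M_\la[f]M_{-\la}[f'])=\Tr'(M_{-\la}[f']M_\la[f])$. This gives $\phi(v^{-\la}y)=\phi(v^\la y)$ for regular $\la$. The regular elements generate $\Lambda$, so $\phi$ descends to the compact complex torus $T/q^\Lambda$. It suffices to show that $\phi$ has no poles.

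Let $\la$ be regular and put $\psi=\Delta_\la(y)\phi(v^{-\la}y)$. By \eqref{eq:phi}, the squared norm of $M_\la[f]$ for $\Tr'$ is $\oint|f|^2\psi$, and its inner product with $L_{\la,0}$ is $\oint f\psi$. Hence
\[
\oint|f|^2\psi\ge0,\qquad \Big|\oint f\psi\Big|^2\le\Tr'(L_{\la,0}^2)\oint|f|^2\psi\qquad(f\in PR).
\]
Since $P\psi$ is continuous on $T_c$, uniform approximation extends these inequalities to all continuous $f$ supported away from the zeros of $P$. The first gives $\psi\ge0$. The second, for $0\le f\le1$, gives $\oint f\psi\le\Tr'(L_{\la,0}^2)$. So $\psi$ is integrable. As $\la$ is regular, $\Delta_\la$ has no zero on $T_c$. Hence $\phi(v^{-\la}y)$ is integrable on $T_c$.

Suppose that $\phi$ has a pole along $\{x^\beta=\zeta v^j\}$. Choose a regular $\la$ with $(\beta,\la)\equiv j$ modulo $2$. By periodicity, $\phi(v^{-\la}y)$ has a pole along $H=\{y^\beta=\zeta\}$. The real torus $H\cap T_c$ lies in no proper analytic subset of $H$. So near some point of $H\cap T_c$, our function is $(y^\beta-\zeta)^{-d}$ times a nonvanishing holomorphic function, with $d\ge1$. This contradicts integrability. Thus $\phi$ is a constant $C$.

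\smallskip
\emph{Step 4. Comparison of the norms.}

Write $(b,b')=\Tr_p(b\rho(b'))$ and $(b,b')'=\Tr'(b\rho(b'))$. By Steps 1--3, for each $\la$ there is a nonzero $z\in R^W$ such that
\[
(u,b)'=C(u,b)\qquad(u\in zA_{\preceq\la},\ b\in A_{\preceq\la}).
\]
Taking $u=b=z$ shows that $C>0$. The Cauchy--Schwarz inequality gives $\sqrt C\,|(u,b)|\le\|u\|\,\|b\|'$.

By Lemma~\ref{lem:lead}(3), for each $\nu\preceq\la$ the space $zA_{\preceq\la}$ contains $M_\nu[f]$ for all $f$ in a nonzero ideal of $R^{W_\nu}$. Such an ideal is dense in $L^2(T_c,\Delta_\nu)^{W_\nu}$. So by \eqref{eq:pair} we may let $u$ tend to $b$ in the norm $\|\cdot\|$. We obtain $\sqrt C\,\|b\|\le\|b\|'$, that is, $D(b\rho(b))\ge0$.

Finally, $D(z\rho(z))=0$, so semidefiniteness gives $D(zA_p)=0$. Since $D$ is a trace, it vanishes on $A_pzA_p$.
\end{proof}

The \emph{normalized} Schur trace is $\langle b\rangle=\Tr(b)/\Tr(1)$. Note that $\Tr(1)\in1+v\cA_0[[v]]$.

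\begin{cor}\label{cor:trace}
For all $b\in\bA$ we have $\langle\varphi(b)\rangle=\sigma\langle b\rangle$.
\end{cor}

\begin{proof}
Let $p$ be unitary, and put $p'=p\circ\sigma$. By Corollary~\ref{cor:bar}, $\varphi$ induces an anti-isomorphism $A_p\to A_{p'}$ which commutes with $\rho$. So $\Tr'=\Tr_{p'}\circ\varphi$ is a positive trace on $A_p$, and $\Tr_p\circ\varphi^{-1}$ is a positive trace on $A_{p'}$.

Apply Proposition~\ref{prop:unique} to both. We find $C,C'>0$ such that $\Tr'-C\Tr_p$ and $\Tr_p-C'\Tr'$ are semidefinite, and each vanishes on a nonzero ideal of $A_p$. As $A_p$ is a domain, the two ideals have a common nonzero element $b$. Evaluating at $b\rho(b)$ gives $CC'=1$. Then $\Tr'-C\Tr_p$ is both positive and negative semidefinite, so it is zero.
\end{proof}

\subsection{The action on the canonical basis}

\begin{prop}\label{prop:phi}
We have $\varphi(L_{\la,\mu})=L_{\mu,\la}$.
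\end{prop}

\begin{proof}
Write $\varphi(L_\gamma)=\sum r_{\gamma'}L_{\gamma'}$. By Corollary~\ref{cor:bar} and Theorem~\ref{thm:basis}, each $r_{\gamma'}$ is fixed by $\rho$ and by the bar involution. By Proposition~\ref{prop:trace} and Corollary~\ref{cor:trace},
\[
\langle\varphi(L_\gamma)^2\rangle=\sigma\langle L_\gamma^2\rangle\in1+v\cA_0[[v]].
\]
Let $v^{-d}$ be the lowest power of $v$ in the $r_{\gamma'}$, and let $r^0_{\gamma'}\in\cA_0$ be its coefficients. The coefficient of $v^{-2d}$ on the left is $\sum r^0_{\gamma'}\rho(r^0_{\gamma'})$. In the group ring $\cA_0$, the constant term of this sum is the sum of the squares of all the integer coefficients of the $r^0_{\gamma'}$. Hence $d=0$, and exactly one of these integers is nonzero, equal to $\pm1$. Bar-invariance gives $r_{\gamma'}=r^0_{\gamma'}$, and the only $\rho$-invariant monomial in $\cA_0$ is $1$. So $\varphi(L_\gamma)=\pm L_{\beta(\gamma)}$ for an involution $\beta$ of $(\Lambda\oplus\Lambda)/W$.

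To find $\beta$ and the signs, specialize at the $\sigma$-fixed point
\[
v=\kappa=1,\qquad(m_1,m_2,m_3,m_4)=(-1,1,-1,1),\qquad\varsigma=-1.
\]
There $T_i=s_i$, $Y^\la=\tau_\la$, $c_\la=1$ and $\pi=|W|$. So $\bA$ maps to $\C[\Lambda\oplus\Lambda]^W$. This ring has a basis of orbit sums $o_{\la,\mu}$ of the monomials $x^\mu\tau_\la$. By (H4), $\varphi(o_\gamma)=o_{\gamma^t}$, where $(\la,\mu)^t=(\mu,\la)$.

Define the size of $(\la,\mu)$ to be $((\la,\la),(\mu,\mu))\in\mathbb N^2$, ordered lexicographically. By Theorem~\ref{thm:basis}, $L_\gamma$ specializes to $o_\gamma$ plus orbit sums of smaller size. Therefore $o_{\gamma^t}$ occurs in the specialization of $L_{\beta(\gamma)}$. So the bijection $\gamma\mapsto\beta(\gamma)^t$ either fixes an element or decreases its size.

If this bijection moved some element, take such an element of least size. Its image would be fixed, contradicting injectivity. Hence $\beta(\gamma)=\gamma^t$. Comparing the coefficients of $o_{\gamma^t}$ shows that the sign is $+$.
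\end{proof}

The group $\mathrm{SL}_2(\Z)$ is generated by $\mathsf S:(\la,\mu)\mapsto(-\mu,\la)$ and $\mathsf T:(\la,\mu)\mapsto(\la,\mu+\la)$. Their images in $\mathrm{SL}_2(\Z/2)\simeq S_3$ are distinct transpositions. We let them act on $\cA$ by $\sigma$ and $\sigma_4$, respectively.

\begin{thm}\label{thm:S}
For $g\in\mathrm{SL}_2(\Z)$, the map $\sum r_\gamma L_\gamma\mapsto\sum g(r_\gamma)L_{g\gamma}$ is a ring automorphism of $\bA$, and $\langle g(b)\rangle=g\langle b\rangle$ for all $b\in\bA$.
\end{thm}

\begin{proof}
These maps form a group action, so it is enough to treat the generators. By \eqref{eq:Tiota} and Proposition~\ref{prop:phi}, $\mathsf T$ acts by $\theta_4$ and $\mathsf S$ acts by $\varphi\circ\iota$. Both are ring automorphisms. We have $\iota(b)_0=b_0$, $\theta_4(b)_0=\sigma_4(b_0)$ and $\sigma_4(\Delta_0)=\Delta_0$. Together with Corollary~\ref{cor:trace}, this gives the assertion about the trace.
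\end{proof}

Since $L_{0,\mu}=\chi_\mu(x)$, we obtain a formula for every 't~Hooft loop, including all its lower coefficients.

\begin{cor}
We have $L_{\la,0}=\chi_\la(Y)$. For coprime integers $r,s$, the elements $L_{r\la,s\la}$ commute, and they multiply like the irreducible characters $\chi_\la$ of $\mathrm{Sp}_{2n}$.
\end{cor}

\begin{example}
Let $n=1$. Let $\chi_s$ and $\chi_c$ be the half-spin characters of $\mathrm{Spin}_8$, with $\varsigma$ a weight of $\chi_s$. The element $L_{1,0}=Y+Y^{-1}$ is the Askey--Wilson operator
\[
L_{1,0}=\su_1+\su_{-1}-\frac{(v+v^{-1})\chi_s+(x+x^{-1})\chi_c}{(v+v^{-1})^2-(x+x^{-1})^2}.
\]
The last term is visibly bar-invariant and vanishes at $v=0$. Using \eqref{eq:Tiota}, we find
\[
L_{0,1}L_{1,0}=v^{-1}L_{1,1}+vL_{1,-1}+\chi_c ,
\]
which is the skein relation on the four-holed sphere; cf.\ \cite{AS24}.
\end{example}

\appendix
%=====================================================
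\section{Facts from equivariant K-theory}\label{app}
%=====================================================

Our K-groups are Grothendieck groups of equivariant coherent sheaves. For $\bZ$, $\bZ'$ and $\cR$ they are defined as in \cite{BFN18,VV10}. One restricts to a finite union $X$ of Schubert varieties and divides the fibers by $\varpi^d\bN_\cO$ for $d\gg0$. The result does not depend on $d$, and one takes the direct limit over $X$. Replacing $G_\cO$ by $G$ does not change these groups. Facts (K1)--(K3) can be found in \cite[Chapter~5]{CG97}.

\begin{itemize}
\item[(K1)] For a closed invariant subset $Y\subset X$, the sequence $K(Y)\to K(X)\to K(X\setminus Y)\to0$ is exact. Pull-back along an equivariant affine bundle is an isomorphism, the Thom isomorphism.

\item[(K2)] Let $E'\subset E$ be equivariant vector bundles, and let $Y\subset E$ be closed and invariant. There is a restriction with supports $K(Y)\to K(Y\cap E')$, compatible with $K(E)\to K(E')$. Under the Thom isomorphisms, restriction from $E$ to $E'$ is the identity, and push-forward from $E'$ to $E$ is multiplication by $\eu(E/E')$.

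\item[(K3)] Let $X$ be projective with finitely many $\breve T$-fixed points. Their classes form a basis of $Q\otimes_RK^{\breve T}(X)$, compatible with proper push-forward. At a smooth fixed point $w$, the coefficient of a class $\mathcal F$ is $\mathcal F|_w/\eu(T_wX)$. Tensoring with a vector bundle multiplies each coefficient by the character of the fiber.

\item[(K4)] The map $\loc:K^{\breve G}(\cR)\to\bD$ takes convolution to composition of difference operators; see \cite[Remark~3.9 and \S5]{BFN18} and \cite[\S8]{FT19}. The opposite convention for convolution gives an isomorphic algebra, by means of $\iota$.
\end{itemize}

\end{document}
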